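# Lamination hulls of finite sets: the exact range of semi-algebraicity, and undecidability of secure two-party computation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Basu, Khorasgani, Maji and Nguyen proved that lamination hulls of finite sets for the cone $\bigcup_i(U+W_i)$ are semi-algebraic when every $W_i$ is a line. They left the other dimensions open. We settle all of them: the theorem extends to one further infinite family and fails in every other case. One counterexample also disproves Sturmfels' conjecture on rank-one convex hulls. We then prove that it is undecidable whether a randomized two-party function can be computed securely, even when one party's input is a single bit.

## 1. Introduction

Let
$$V=U\oplus W_1\oplus\dots\oplus W_k,\qquad \Lambda=\bigcup_i\,(U+W_i).$$
The *type* of this decomposition is $(d_0;d_1,\dots,d_k)$, where $d_0=\dim U$, $d_i=\dim W_i$ and $d_1\ge\dots\ge d_k\ge1$. We assume $k\ge2$, since $k=1$ gives ordinary convexity.

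A set is *$\Lambda$-convex* if it contains the segment $[v,v']$ whenever it contains $v,v'$ and $v-v'\in\Lambda$. A function $V\to\mathbb R$ is $\Lambda$-convex if it is convex on every segment with direction in $\Lambda$. Such a function is separately convex in suitable coordinates, hence locally Lipschitz [8].

Let $S\subset V$ be finite. Its *lamination hull* $H(S)$, written $G^{(\infty)}_\Lambda(S)$ in [1], is its smallest $\Lambda$-convex superset. Its *functional hull* is
$$K(S)=\{v:\Psi(v)\le0\text{ for every $\Lambda$-convex $\Psi$ with }\Psi|_S\le0\}.$$
The set $K(S)$ is compact and $\Lambda$-convex, and $H(S)\subseteq K(S)\subseteq\operatorname{conv}S$.

### Previous results

Basu, Khorasgani, Maji and Nguyen [1, Theorem 2] proved that if $d_1=\dots=d_k=1$, then $H(S)$ is semi-algebraic and a description of it is computable. Their announcement [2] had claimed this for $k=2$ and all dimensions. They withdrew that claim in [1] and left the question open.

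The functional hull is known to be semi-algebraic in types $(0;1,\dots,1)$ (Matoušek–Plecháč [11]), $(0;2,1)$ (Angulo–García-Gutiérrez [5]) and $(1;1,1)$ (Meroni–Raiţă [12]). Sturmfels conjectured that the *rank-one convex hull* of any finite set of matrices is semi-algebraic [12, Conjecture 1.3]. This is the functional hull for the cone of matrices of rank at most one.

Securely computable two-party functions have been characterized for deterministic outputs (Kushilevitz [10], and independently Beaver) and for three outputs (Data–Prabhakaran [9]). By [1, 3], perfect security is decidable when both inputs are bits.

### New results

**Theorem 1.** *The hull $H(S)$ is semi-algebraic for every finite $S\subset V$ if and only if*

*(a) $d_1=1$, or*

*(b) the type is $(0;2,1,\dots,1)$.*

*In case (b), $H(S)$ is semi-linear and a quantifier-free description is computable. In every type outside (a) and (b), some finite $S$ has a hull that is not definable in any o-minimal expansion of $\mathbb R$.*

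Sufficiency of (a) is the theorem of [1]. We prove the rest.

**Theorem 2.** *For all $n\ge2$ and $m\ge3$ there is a set of seven real $n\times m$ matrices whose rank-one convex hull is not semi-algebraic.*

**Theorem 3.** *The following problems are undecidable for rational input data.*

1. *Does a given randomized function have a perfectly secure protocol? Here Alice has 74 possible inputs, Bob has 2, and there are at most 221 outputs.*
2. *Does a given randomized function have statistically secure protocols? Here Alice has 76 possible inputs, Bob has 2, and there are at most 152 outputs.*
3. *Is $v\in H(S)$, in type $(0;73,1)$? Is $v\in K(S)$, in type $(0;75,1)$?*

The security notions are defined in Section 4. In particular, the general decision procedure announced in [2] cannot exist. We do not settle Sturmfels' conjecture for $2\times2$ matrices, and the constants in Theorem 3 are not optimized.

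## 2. The new semi-linear case

We solve systems of inequalities between planar convex sets. Unlike the systems in [1], these involve intersections.

**Proposition 4.** *Let $P_1,\dots,P_n\subset\mathbb R^2$ be finite, and let $\mathcal R$ be a set of triples of indices. Let $(X_i)$ be the least tuple of convex sets satisfying*
$$P_i\subseteq X_i,\qquad X_i\cap X_j\subseteq X_l\quad\text{for }(i,j,l)\in\mathcal R.$$
*Then each $X_i$ is semi-linear, and a description of it is computable.*

*Proof.* The constant tuple $\operatorname{conv}\bigcup P_i$ is a solution, and solutions are closed under intersection. So the least solution exists and is bounded.

Let $p=|\bigcup P_i|$. Remove from the $x$-axis the abscissae of these points and the endpoints of the projections of the $X_i$. At most $p+2n+1$ open intervals remain. Let $J$ be an open subinterval of one of them. Each $X_i$ with points over $J$ has a convex lower boundary function $f_i$ and a concave upper boundary function $g_i$ on $J$. There are at most $2n$ such functions, all continuous.

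**Claim.** Suppose exactly $r\ge1$ boundary functions are non-affine on $J$. Then $J$ can be cut into at most $C=(8n^2+1)(2n+1)$ open intervals, on each of which fewer than $r$ are non-affine.

Consider all pairs of boundary functions in which the first is convex on $J$ and the second is concave on $J$. Affine functions count as both. The difference of such a pair is convex, so its zero set is an interval or has at most two points. After at most $8n^2$ cuts, the members of each pair are identical or nowhere equal on each remaining interval.

Let $J'$ be one of these intervals on which all $r$ functions are still non-affine. After a reflection we may assume that
$$\mathcal N=\{i:f_i\text{ is non-affine on }J'\}$$
is nonempty. All boundary functions other than these $f_i$ are concave on $J$. Their graphs over $J'$ therefore miss the graphs of the $f_i$, $i\in\mathcal N$.

We show that $f=\min_{i\in\mathcal N}f_i$ is concave on $J'$. Otherwise $f$ dips below one of its chords, hence below some strictly convex parabola through the ends of that chord. Lower this arc of parabola until it touches the graph from below, and take its tangent at a point of contact. This gives $x_0\in J'$ and an affine $\ell$ such that $f(x_0)=\ell(x_0)$ and $f>\ell$ on a punctured neighbourhood of $x_0$.

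Put $o=(x_0,f(x_0))$ and $\mathcal N_0=\{i\in\mathcal N:f_i(x_0)=f(x_0)\}$. Choose an open disc $B$ about $o$, lying over $J'$, that meets no boundary graph except those of the $f_i$ with $i\in\mathcal N_0$. Every $X_j$ with $j\notin\mathcal N_0$ either contains $B$ or misses it.

For $i\in\mathcal N_0$, the line $y=\ell(x)$ supports the compact convex set $\overline{X_i}$ at $o$ alone. So for small $\varepsilon>0$ the caps
$$X_i\cap\{y<\ell(x)+\varepsilon\},\qquad i\in\mathcal N_0,$$
are nonempty and lie in $B$. Remove them from these $X_i$.

The new sets are convex and contain the $P_i$. A removed point now belongs to exactly the same sets as did a point of $B$ directly below $o$. Hence all intersection conditions still hold. This contradicts minimality, so $f$ is concave.

It follows that each set $\{f_i-f\le0\}$, $i\in\mathcal N$, is an interval on which $f_i$ is affine. These intervals cover $J'$. Cutting at their at most $2n$ endpoints proves the claim.

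By repeated use of the claim, all boundary functions are affine on each of at most $N=(p+2n+1)C^{2n}$ intervals. Thus $\overline{X_i}$ is a possibly degenerate polygon with at most $2N+2$ edges. The set $X_i$ contains its relative interior and meets each edge in an interval. So $X_i$ is a union of cells of an arrangement of $6N+6$ lines.

Finally, $v\in X_i$ if and only if $v$ lies in the $i$-th member of every solution whose members are such unions. Since $N$ is explicit, this is a first-order formula over the reals. Quantifier elimination [7] gives the algorithm. ∎

**Proof of Theorem 1 in case (b).** Write $V=\mathbb R^2\times\mathbb R^{k-1}$. The coordinates of $S$ divide each axis of $\mathbb R^{k-1}$ into points and open intervals. Call the products of these pieces *cells*.

An increasing homeomorphism of one axis that fixes those coordinates preserves $S$ and $\Lambda$-convexity. It therefore preserves $H(S)$. Hence $H(S)=\bigcup_cX_c\times c$, where $c$ runs over the cells.

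A set of this form is a $\Lambda$-convex superset of $S$ exactly when:

- each $X_c$ is convex and contains the points of $S$ over $c$;
- $X_{c'}\cap X_{c''}\subseteq X_c$ whenever an axis-parallel segment from $c'$ to $c''$ meets $c$.

Now apply Proposition 4. ∎

## 3. Three counterexamples in dimension four

The examples spiral around a square, as in the classical configurations of Aumann–Hart [6] and Tartar [15] and the non-stabilizing example of [4].

### 3.1 Two tools

Call a tuple of convex functions $\psi_0,\dots,\psi_L:W\to[0,\infty)$ *admissible* if $2\psi_j\le\psi_{j-1}+\psi_{j+1}$ for $0<j<L$.

Define its *interpolant* $\Psi(x,t)$ by setting $\Psi(\cdot,j)=\psi_j$ and interpolating linearly in $t$. Extend it by $(1-t)\psi_0$ for $t\le0$ and by $(1+t-L)\psi_L$ for $t\ge L$. Then $\Psi$ is convex in $x$. It is also convex in $t$, because its successive slopes satisfy
$$-\psi_0\le\psi_1-\psi_0\le\dots\le\psi_L-\psi_{L-1}\le\psi_L.$$

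For $\dim W=2$, the following recursion appears in [5].

**Lemma 5.** *In type $(0;d,1)$, let $S=\bigcup_{j=0}^LS_j\times\{j\}\subset W\times\mathbb R$. Let $K_j\subset W$ be the slice of $K(S)$ at $t=j$. Then $K_0=\operatorname{conv}S_0$, $K_L=\operatorname{conv}S_L$, and*
$$K_j=\operatorname{conv}\bigl(S_j\cup(K_{j-1}\cap K_{j+1})\bigr)\qquad(0<j<L).$$

*Proof.* The inclusions $\supseteq$ follow from $\Lambda$-convexity. For $j=0,L$, the reverse inclusions follow from $K(S)\subseteq\operatorname{conv}S$.

Let $0<j<L$, and let $x$ lie outside the right-hand side, which is compact and convex. Choose an affine $\ell$ that is negative on this set and positive at $x$. Let $\mathcal A$ be the convex cone of admissible tuples with $\psi_i=0$ on $S_i$ for all $i$.

If $\ell(y)\ge0$, then one of $(y,j\pm1)$ lies outside $K(S)$. Restricting the positive part of a separating function to integer levels gives a tuple in $\mathcal A$ with $(\psi_{j-1}+\psi_{j+1})(y)>0$. The constant tuple $\operatorname{dist}(\cdot,\operatorname{conv}\bigcup S_i)$ also lies in $\mathcal A$, and a multiple of it dominates $\ell$ outside a ball.

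By compactness, some tuple in $\mathcal A$ satisfies $\psi_{j-1}+\psi_{j+1}\ge2\ell$ everywhere. Replace $\psi_j$ by $\max(\psi_j,\ell)$. The tuple stays in $\mathcal A$, and its interpolant shows that $x\notin K_j$. ∎

In each example below, a countably infinite set is definable from the hull. The hull is therefore not definable in any o-minimal structure, and in particular is not semi-algebraic.

### 3.2 Type (1;2,1)

Write points as $(r,t;s,u)$, with $(r,s)\in W_1$, $t\in W_2$ and $u\in U$. Let $S$ consist of the seven points
$$(2,1;1,1),\quad(2,3;0,0),\quad(2,3;1,0),\quad(0,2;0,0),$$
$$(1,0;0,0),\quad(1,0;\tfrac12,0),\quad(3,1;0,0).$$

Suppose $(2,1;s,u)\in H(S)$ with $0\le s\le1$. Take midpoints successively with the hull points $(2,3;s,0)$, $(0,2;0,0)$, $(1,0;s/2,0)$ and $(3,1;0,0)$. Each step has direction in $\Lambda$, and we obtain
$$(2,2;s,\tfrac u2),\quad(1,2;\tfrac s2,\tfrac u4),\quad(1,1;\tfrac s2,\tfrac u8),\quad(2,1;\tfrac s4,\tfrac u{16}).$$
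So the fibre of $H(S)$ over $(r,t)=(2,1)$ contains $(4^{-n},16^{-n})$ for all $n\ge0$. This fibre is convex, so it contains the chords joining consecutive points. The $n$-th chord lies on the line $u=a_ns-b_n$, where $a_n=5\cdot4^{-n-1}$ and $b_n=4^{-2n-1}$.

Define functions of $(r,s)$ by
$$\ell_n=a_ns-b_n(3-r),\qquad \ell_n'=\tfrac12a_ns-\tfrac14b_nr,$$
$$\psi_1=\sup_{n\ge0}\ell_n,\qquad\psi_2=\sup_{n\ge0}\ell_n'.$$
Both suprema are convex, Lipschitz and nonnegative.

On $r=2$ we have $2\psi_2=\psi_1$. On $r=1$ we have $2\ell_{n+1}=\ell'_n$, and also $2\ell_0\le\ell_0'$ when $s\le\frac12$. Hence $2\psi_1\le\psi_2$ on $I=\{1\}\times[0,\frac12]$. For large $C$, setting $\psi_0=C\operatorname{dist}(\cdot,I)$ and $\psi_3=C|r-2|$ therefore gives an admissible tuple.

Let $\Psi$ be its interpolant. Then $\Psi-u$ is $\Lambda$-convex and vanishes on $S$. So for both $H(S)$ and $K(S)$, and for $0<s\le1$,
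$$\min\{u:(2,1;s,u)\text{ lies in the hull}\}=\psi_1(2,s).$$
The corners of this function are exactly the points $4^{-n}$, $n\ge1$. Neither hull is definable.

### 3.3 Type (0;2,2)

Use the same coordinates, now with $(r,s)\in W_1$ and $(t,u)\in W_2$. Call $(r,t)$ the *base* of a point. Let
$$c_0=(2,1),\quad c_1=(2,2),\quad c_2=(1,2),\quad c_3=(1,1),$$
with indices modulo 4. For $n\in\mathbb Z$ put
$$v_n=(c_n;\,2^{-\lfloor n/2\rfloor},2^{-\lceil n/2\rceil}),\qquad w_n=2v_{n+1}-v_n.$$
Then $w_n-v_n\in\Lambda$.

Let $I_i$ be the segment with base $2c_{i+1}-c_i$ and with fibre $[0,1]\times\{0\}$ for even $i$, or $\{0\}\times[0,1]$ for odd $i$. Let $S$ consist of $v_0$ and the endpoints of $I_0,\dots,I_3$. For $n\ge0$ we have $w_n\in I_{n\bmod4}$. By induction, $v_n\in H(S)$ for all $n\ge0$.

Let $Y$ be the union of the four lines containing the $I_i$, all segments $[v_n,w_n]$ with $n\in\mathbb Z$, and all points with base in $(1,2)^2$. We check that $Y$ is $\Lambda$-convex. Two points with difference in $\Lambda$ have their bases on a common axis-parallel line.

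Suppose this line is $r=2$. Over it, $Y$ consists of the line $\{t=3,\ u=0\}$ and the segments
$$\{s=4^{-j},\ u=4^{-j}(3-t)/2,\ 1\le t\le3\},\qquad j\in\mathbb Z.$$
Two distinct such points with equal $s$ lie on one segment. Two with equal $(t,u)$ lie on the line. In both cases $Y$ contains the segment between them. The other three side lines of the square are handled in the same way.

On any other axis-parallel line, the bases of points of $Y$ form the empty set, a chord of the square, or a single point on a side line. The last case has been treated. In the case of a chord, either the two bases coincide on a side line, or the open segment between the two points lies over the open square. So $Y$ is $\Lambda$-convex.

Thus $H(S)\subseteq Y$. The fibre of $H(S)$ over $c_0$ is an infinite subset of $\{v_{4j}:j\in\mathbb Z\}$, so $H(S)$ is not definable.

### 3.4 Type (0;3,1)

On $W_1=\mathbb R^3$ let $\rho(x_1,x_2,x_3)=(-x_2,x_1,x_3)$ and $p=(-3,1,0)$. Define the $\rho^2$-invariant polytope
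$$R=\{|x_1|\le1,\ |x_2|\le1,\ |x_1-2x_2|\le1,\ 0\le x_3\le10-|3x_1-x_2|\}.$$
Let $S_0$ be its vertex set. Put $S_1=\{p,\rho^2p\}$, $S_2=\rho S_1$ and $S_3=\rho S_0$. The set $S=\bigcup S_j\times\{j\}$ and both its hulls are invariant under $(x,t)\mapsto(\rho x,3-t)$. Write $H_j$ and $K_j$ for their slices. Lemma 5 gives
$$K_1=\operatorname{conv}\bigl(S_1\cup(R\cap\rho^{-1}K_1)\bigr).\tag{1}$$

For $n\ge0$ put $L_n(x)=5\cdot2^n(1-x_2)+2^{-n}(5+3x_1+4x_2)$. Then $x_3\le L_n$ on $S_1$, and $x_3\le L_0$ on $R$. Moreover,
$$L_{n+1}(x)-L_n(\rho x)=5(2^n-2^{-n-1})(1+x_1-2x_2)\ge0\quad\text{on }R.$$
By (1) and induction, $x_3\le L_n$ on $K_1$ for every $n$.

Now set
$$s_n=\frac6{5(4^n+1)},\qquad h_n=\frac{18\cdot2^n}{4^n+1},\qquad z_n=(1-2s_n,\,1-s_n,\,h_n).$$
All $z_n$ lie in $R$. The point $z_0=(-\frac15,\frac25,9)$ also lies in $\rho R$, so $z_0\in H_1$. Direct substitution gives
$$\rho z_{n+1}=\theta_nz_n+(1-\theta_n)p,\qquad\theta_n=\frac{2(4^n+1)}{4^{n+1}+1}\in(0,1).$$
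If $z_n\in H_1$, then $\rho z_{n+1}\in H_1\cap H_3\subseteq H_2$. By symmetry, $z_{n+1}\in H_1$. Thus every segment $[z_n,z_{n+1}]$ lies in $H_1$.

Since $L_n(z_n)=L_{n+1}(z_n)=h_n$, the equality $x_3=L_{n+1}$ holds on that segment. Consequently the function
$$s\longmapsto\max\{x_3:(1-2s,1-s,x_3)\in H_1\}$$
is affine on $[s_{n+1},s_n]$, with slope $5\cdot2^{n+1}-5\cdot2^{-n}$. These slopes are distinct, so $H(S)$ is not definable.

### 3.5 Proofs of Theorems 1 and 2

A type outside (a) and (b) has $d_1\ge2$, and satisfies $d_0\ge1$, $d_2\ge2$ or $d_1\ge3$. So $V$ has a subspace on which $\Lambda$ restricts to one of the three types above. The hull of a subset of this subspace stays inside it. This completes the proof of Theorem 1. ∎

For Theorem 2, embed the space $V$ of §3.2 by
$$(r,t;s,u)\longmapsto\begin{pmatrix}u&r&s\\t&0&0\end{pmatrix},$$
padded with zeros. The matrices of rank at most one in $V$ form exactly $\Lambda$. Hence the rank-one convex hull satisfies $K(S)\subseteq S^{rc}\subset V$. We prove $S^{rc}=K(S)$ by Šverák's extension device [14].

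Let $v\in V\setminus K(S)$. By mollification there is a smooth $\Lambda$-convex $\Psi$ with $\Psi(v)>\max_S\Psi$. Let $\Pi$ be the orthogonal projection onto $V$, and set
$$\Phi(X)=\Psi(\Pi X)+\varepsilon|X|^2+c|X-\Pi X|^2.$$
Fix $\varepsilon>0$ so small that $\Phi(v)>\max_S\Phi$. Choose $\varrho$ with $S\cup\{v\}\subset\{|X|<\varrho\}$.

On the ball $|X|\le2\varrho$, the sum of the first two terms has positive second derivative in all unit rank-one directions sufficiently near $V$, by compactness. For large $c$, the third term dominates in the remaining directions. So $\Phi$ is rank-one convex on this ball.

For large $C$, the function $\max\{\Phi,\,C(|X|^2-\varrho^2)\}$ equals $\Phi$ on $S\cup\{v\}$ and equals the quadratic near the boundary of the ball. Extending it by the quadratic gives a rank-one convex function separating $v$ from $S$. Thus $S^{rc}=K(S)$, which is not semi-algebraic by §3.2. ∎

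## 4. Protocols and hulls

A *randomized function* assigns to each pair of inputs $(i,j)$ a distribution $f(\cdot\mid i,j)$ on a finite output set. Alice holds $i$ and Bob holds $j$.

A *protocol* is a finite rooted tree. Each internal node belongs to one party, who chooses a child with probabilities depending on that party's input. Each leaf, or transcript, $\tau$ carries an output $z_\tau$.

We use the standard semi-honest notion of security. A protocol is *$\varepsilon$-secure* for $f$ if there are distributions $\sigma_A(\cdot\mid i,z)$ and $\sigma_B(\cdot\mid j,z)$ on transcripts, the simulators, with the following property. For all $i,j$, the law of $(\tau,z_\tau)$ is within $\ell^1$-distance $\varepsilon$ of each of the two laws
$$f(z\mid i,j)\,\sigma_A(\tau\mid i,z),\qquad f(z\mid i,j)\,\sigma_B(\tau\mid j,z).$$
We call $f$ *perfectly realizable* if it has a $0$-secure protocol. We call it *statistically realizable* if it has an $\varepsilon$-secure protocol for every $\varepsilon>0$.

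The link with lamination hulls is due to [3]. We prove the version we need, including errors.

Work in $W\times\mathbb R$, of type $(0;d,1)$. A *splitting tree* is a finite rooted tree whose nodes carry a mass $m>0$ and a point $v=(x,t)$, subject to two conditions at each internal node:

- the vector $m(1,v)$ is the sum of the corresponding vectors of the children;
- the children all have the same $x$, or all have the same $t$.

The root point lies in the lamination hull of the leaf points. Jensen's inequality holds along the tree for $\Lambda$-convex functions.

Let $\mu$ be a rational probability measure with finite support $Z$ and barycentre $v_*=(x_*,t_*)$. Suppose $\mu$ is *balanced*, meaning $\int tx\,d\mu=t_*x_*$. Choose a rational simplex with centroid $x_*$ and a rational interval with midpoint $t_*$, whose product $\Delta$ contains $Z$ in its interior. Let $\alpha_1,\dots,\alpha_{d+1}$ and $\beta_1,\beta_2$ be their barycentric coordinates, scaled to equal 1 at $x_*$ and $t_*$. Put
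$$B(x,t)_{ij}=\alpha_i(x)\beta_j(t),\qquad f_\mu(z\mid i,j)=\mu(z)B(z)_{ij}\quad(z\in Z).$$
Balance gives $\sum_zf_\mu(z\mid i,j)=1$. So $f_\mu$ is a randomized function with positive rational entries, with $d+1$ inputs for Alice and two for Bob.

**Lemma 6.**

*(a) If $f_\mu$ is perfectly realizable, then $v_*\in H(Z)$. If it is statistically realizable, then $v_*\in K(Z)$.*

*(b) Suppose a splitting tree has root $v_*$ of mass 1 and all its leaves in $\operatorname{conv}Z$. Suppose that, apart from exceptional leaves of total mass $\eta$, its leaves form a measure $\le\mu$. Then $f_\mu$ has a $4(d+1)\eta$-secure protocol.*

*Proof.* (a) Take an $\varepsilon$-secure protocol. Let $M_\nu(i,j)$ be the probability of reaching node $\nu$. It factors as $a(i)b(j)$ with $a,b\ge0$. Discard the nodes with $M_\nu=0$. For the others, $M_\nu=m_\nu B(v_\nu)$ with $m_\nu>0$ and $v_\nu\in\Delta$.

The row and column means of $B(v)$ are $\alpha(x)$ and $\beta(t)$. So there is a linear map $\mathcal L$ with $\mathcal LB(v)=(1,v)$. Each internal $M_\nu$ is the sum of the matrices of its children, and each move changes only one factor. Hence the pairs $(m_\nu,v_\nu)$ form a splitting tree with root $v_*$ of mass 1.

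Put $r_\tau(i,j)=M_\tau(i,j)/f_\mu(z_\tau\mid i,j)$. Security against Alice shows that changing $j$ changes the vector $(r_\tau)_\tau$ by $O(\varepsilon)$ in $\ell^1$. Security against Bob gives the same for $i$. The constants do not depend on the protocol. With $c_\tau=r_\tau(1,1)\mu(z_\tau)$, we get
$$\sum_\tau\|M_\tau-c_\tau B(z_\tau)\|=O(\varepsilon).$$
Applying $\mathcal L$ yields $\sum_\tau m_\tau\|v_\tau-z_\tau\|=O(\varepsilon)$.

If $\varepsilon=0$, all leaves lie in $Z$, so $v_*\in H(Z)$. In general, let $\Psi$ be $\Lambda$-convex and nonpositive on $Z$. It is Lipschitz on $\Delta$, so $\Psi(v_*)\le\sum m_\tau\Psi(v_\tau)\le O(\varepsilon)$. Let $\varepsilon\to0$.

(b) Put $M_\nu=m_\nu B(v_\nu)$. These matrices are positive, and the root matrix has all entries 1. Since $B$ is affine in each of $x$ and $t$, each internal matrix is the sum of those of its children. At each node, the ratios $M_{\rm child}(i,j)/M_\nu(i,j)$ depend only on $i$ or only on $j$. They define a protocol that reaches $\nu$ with probability $M_\nu(i,j)$.

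Label each non-exceptional leaf by its point, and label the others arbitrarily. Given $z$, let both simulators choose each non-exceptional leaf at $z$ with probability $m_\tau/\mu(z)$, assigning any remaining probability arbitrarily.

The real and simulated laws all give $(\tau,z_\tau)$ probability at least $M_\tau(i,j)$ for each non-exceptional $\tau$. Since $B_{ij}\le2(d+1)$ on $\Delta$, this common mass is at least $1-2(d+1)\eta$. The bound follows. ∎

## 5. Simulating linear rules by lamination

Split $E=\mathbb R^n$ into coordinate subspaces $E_0\oplus E_1$, with projections $\pi_0,\pi_1$. Write $\langle y\rangle$ for the sum of the coordinates of $y$. Call $y$ *pure* if $y\ge0$ and $y\in E_0\cup E_1$.

A *rule system* is a list of rational pairs $p_r\to q_r$, $1\le r\le m$, in which each $q_r$ is pure and nonzero and $\langle q_r\rangle>8\langle p_r\rangle$. Let $P,Q$ be the matrices with columns $p_r,q_r$, and put $\partial=Q-P$. A *flow* is a nonnegative vector in $\mathbb R^m$.

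On $E\times E$ define $\omega(y,y')=\langle y\rangle+2\langle y'\rangle$. Let $W=\{\omega=1\}$, an affine space of dimension $2n-1$. For $\omega(a)>0$, the *packet* $[a]_t$ is the point $(a/\omega(a),t)\in W\times\mathbb R$ carrying mass $\omega(a)$. Packets with $a=0$ are ignored. The two *merges*
$$[a]_t,\ [a']_t\ \longmapsto\ [a+a']_t,\qquad [a]_{t-1},\ [a]_{t+1}\ \longmapsto\ [2a]_t$$
are valid nodes of a splitting tree.

Let $S$ consist of the points of the packets
$$[q_r,-4p_r]_2,\qquad[e,0]_{4b},\qquad[-2\pi_0e,2e]_1,\qquad[-2\pi_1e,2e]_3.\tag{2}$$
Here $r$ runs over the rules, $b\in\{0,1\}$, and $e$ runs over the standard basis of $E_b$. All these packets have positive mass, and $|S|\le m+3n$.

For a flow $F$, define a measure $\mu(F)$ on $S$ as follows. Take the packet of rule $r$ with weight $F_r$, and each of the three packets of $e$ with weight $(QF)_e$. This measure is linear in $F$. Summing over its weighted packets $[a]_t$ gives
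$$\sum a=(0,4\partial F),\qquad\sum(t-2)a=0.$$
So for $F\ne0$, the normalization of $\mu(F)$ is balanced, and its barycentre is the point of $[0,\partial F]_2$. For rational $F$, denote the resulting randomized function by $f_F$. It has $2n$ inputs for Alice, two for Bob, and at most $m+3n$ outputs.

**Lemma 7.** *Let $\varphi$ be a flow with $P\varphi\ge0$ and $Q\varphi$ pure. Then $[0,4P\varphi]_2$ and the packets of $\mu(\varphi)$ can be merged into $[0,4Q\varphi]_2$.*

*Proof.* By symmetry assume $q=Q\varphi\in E_0$. Merging $\mu(\varphi)$ level by level gives
$$[q,-4P\varphi]_2,\qquad[q,0]_0,\qquad[-2q,2q]_1,\qquad[0,2q]_3.$$
Merge these into $[0,4P\varphi]_2$ in the order listed. The results are $[q,0]_2$, $[2q,0]_1$, $[0,2q]_1$ and $[0,4q]_2$. ∎

The next lemma bounds the hulls from above. A *split cone* is a sum $Y=Y_0+Y_1$, where $Y_b\subseteq E_b$ is a convex cone of nonnegative vectors containing 0.

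**Lemma 8.**

*(a) Let $Y$ be a split cone. Suppose that $Q\varphi\in Y$ for every flow $\varphi$ with $P\varphi\in Y$ and $Q\varphi$ pure. Then $[0,y]_2\in H(S)$ implies $y\in Y$.*

*(b) There is a split cone $Y$ with two properties. First, $[0,y]_2\in K(S)$ implies $y\in Y$. Second, every pure $z\in Y$ equals $Q\varphi$ for some flow $\varphi$ with $P\varphi\in Y$.*

*Proof.* For any split cone $Y$, define five convex cones in $E\times E$, where $b=0,1$:
$$\begin{aligned}
X_{4b}&=\{(z,0):z\in E_b,\ z\ge0\},\\
X_{1+2b}&=\{(z-\pi_by,\,y):z\in Y_b,\ y\ge0\},\\
X_2&=\{(Q\varphi,\,y-4P\varphi):\varphi\ge0,\ y\in Y\}.
\end{aligned}$$
Each $X_j$ contains the vectors of level $j$ in (2). Since $E_0\cap E_1=0$,
$$X_1\cap X_3=0\times Y,\qquad X_0\cap X_3=X_0\cap X_4=X_1\cap X_4=0.\tag{3}$$
A flow with $Q\varphi=0$ is zero. Hence
$$(0,y)\in X_2\iff y\in Y.\tag{4}$$
Directly from the definition,
$$(z,0)\in X_2\iff z=Q\varphi\text{ for some flow with }P\varphi\in Y.\tag{5}$$

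(a) By (5) and the hypothesis, $X_0\cap X_2\subseteq X_1$ and $X_2\cap X_4\subseteq X_3$. Together with (3) and (4), this gives $X_i\cap X_l\subseteq X_j$ whenever $i<j<l$.

Consider the set with slice $X_j\cap W$ at $t=j$, and slice $X_j\cap X_{j+1}\cap W$ for $j<t<j+1$. It is $\Lambda$-convex and contains $S$, so it contains $H(S)$. Apply (4).

(b) Let $\widehat K_j$ be the cone generated by the slice $K_j$, and put
$$Y_b=\{z\in E_b:z\ge0,\ (z,0)\in\widehat K_2\}.$$
Lemma 5 gives $\widehat K_j=X_j$, first for $j=0,4$, then for $j=1,3$, and then, using (3), for $j=2$. Apply (4) and (5). ∎

## 6. Proof of Theorem 3

We use the following theorem on probabilistic automata, stated in transposed form. For a binary word $w$, let $A_w$ denote the corresponding product of $A_0,A_1$. On $\mathbb R^{18}$ put $g(a)=a_1-\langle a\rangle/18$.

**Theorem (Rote [13, Theorem 1(c)]).** *Given rational column-stochastic $18\times18$ matrices $A_0,A_1$ and a rational probability vector $\xi$, it is undecidable whether $g(A_w\xi)>0$ for some $w$. The same holds with $\ge$ in place of $>$.*

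Below, $a^0$ and $a^1$ denote the copies of a vector $a$ in $E_0$ and $E_1$.

### 6.1 Perfect security

Let $E_0=\mathbb R^{18}$ and $E_1=\mathbb R^{18}\oplus\mathbb Rh$, so that $n=37$. Use these rules:

1. $0\to9\xi^0$.
2. $e_i^b\to9(A_be_i)^0$, for $b=0,1$ and $1\le i\le18$.
3. $e_i^0\to9e_i^1$, for $1\le i\le18$.
4. $c^1\to9h$, for each of the 18 vertices $c$ of the simplex $\{c\ge0:\langle c\rangle=1,\ g(c)\ge0\}$.
5. $h\to9e$, for every standard basis vector $e$ of $E$, including $h$.

There are 110 rules, so $|S|\le221$.

Let $\gamma_e$ be the unit flow on the rule $h\to9e$. Define a linear map $\Gamma$ on $E$ by $\Gamma(e)=\gamma_e/9+\gamma_h/72$. Then $\partial\Gamma(y)=y$. Writing $\mathbf1$ for all-ones vectors, put
$$y_*=P\mathbf1+\mathbf1,\qquad F=\mathbf1+\Gamma(y_*).$$
This is a computable rational flow, and $\partial F=Q\mathbf1+\mathbf1$. We prove that the following are equivalent:

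- (i) $g(A_w\xi)\ge0$ for some $w$;
- (ii) $f_F$ is perfectly realizable;
- (iii) $[0,\partial F]_2\in H(S)$.

**(ii) implies (iii).** This is Lemma 6(a).

**(iii) implies (i).** Suppose (i) fails. Let $C$ be the convex cone generated by all the vectors $A_w\xi$. Then $g<0$ on $C\setminus\{0\}$. We check the hypothesis of Lemma 8(a) for $Y=C^0+C^1$.

Let $P\varphi=a^0+\tilde a^{\,1}$ with $a,\tilde a\in C$, and let $Q\varphi$ be pure. The $h$-coordinate of $P\varphi$ is zero, so no rule of kind 5 is used.

If $Q\varphi\in E_0$, only kinds 1 and 2 are used. Then $Q\varphi=9(\lambda\xi+A_0a+A_1\tilde a)^0\in Y$ for some $\lambda\ge0$.

If $Q\varphi\in E_1$, only kinds 3 and 4 are used. Then $g(\tilde a)\ge0$, so $\tilde a=0$ and $Q\varphi=9a^1\in Y$.

Lemma 8(a) therefore applies. Since $\partial F$ has a positive $h$-coordinate, it is not in $Y$. So (iii) fails.

**(i) implies (ii).** The flow $F$ was fixed without knowing the word $w$. We use the computation along $w$ with very small weight, and then correct the resulting error exactly.

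Let $D$ consist of 0 and all flows $G$ such that $\partial G\ge0$ and $\mu(G)$ is the leaf measure of a splitting tree. The root of such a tree is $[0,4\partial G]_2$. Roots at level 2 can be merged, so $D$ is a convex cone. For a flow $\varphi$, Lemma 7 gives
$$G\in D,\quad P\varphi=\partial G,\quad Q\varphi\text{ pure}\quad\Longrightarrow\quad G+\varphi\in D,\quad\partial(G+\varphi)=Q\varphi.\tag{6}$$

Using kinds 1–3 in (6) and rescaling, we see that $\partial D$ contains $(A_w\xi)^0$ and $(A_w\xi)^1$ for every $w$. By (i) and kind 4, there is $G\in D$ with $\partial G=h$.

For each basis vector $e$, (6) shows that $(G+\gamma_e)/9$ lies in $D$ and is mapped to $e$ by $\partial$. In particular we may repeatedly replace $G$ by $(G+\gamma_h)/9$. These iterates converge to $\gamma_h/8$. So we may assume that
$$\delta=(G-\gamma_h/8)/9$$
is as small as we wish.

We have $(G+\gamma_e)/9=\Gamma(e)+\delta$. Hence, for all $y\ge0$, the flow $\Gamma(y)+\langle y\rangle\delta$ lies in $D$ and is mapped to $y$ by $\partial$. Take $y=p_r$, which is nonnegative here, and apply (6) with the unit flow $\mathbf1_r$ on rule $r$. This gives
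$$\mathbf1_r+\Gamma(p_r)+\langle p_r\rangle\delta\in D.$$
Nonnegative combinations of these two families of flows show that
$$\varphi+\Gamma(y)+\langle y\rangle\delta\in D\qquad\text{whenever }\varphi\ge0\text{ and }y\ge P\varphi.$$
Choose $y=y_*$ and $\varphi=\mathbf1-\langle y_*\rangle\delta$. Both inequalities hold when $\delta$ is small, and the resulting flow is exactly $F$. Thus $F\in D$. Lemma 6(b), with $\eta=0$, gives (ii).

By Rote's theorem, (ii) and (iii) are undecidable. Here Alice has $2n=74$ inputs and $\dim W=73$.

### 6.2 Statistical security

On $\mathbb R^{19}=\mathbb R^{18}\times\mathbb R$ define
$$T_b(a,c)=(A_ba,\,-g(A_ba)),\qquad\zeta=(\xi,\,-g(\xi)).$$
Then $T_w\zeta\ge0$ for all $w$ if and only if no $w$ satisfies $g(A_w\xi)>0$.

Let $E_0=E_1=\mathbb R^{19}$. Use $m=n=38$ rules, indexed by the basis of $E$ and given by
$$Py^b=(T_0y)^0+(T_1y)^1,\qquad Q=\kappa I.$$
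Here $\kappa$ is an integer larger than eight times the $\ell^1$ operator norm of $P$. Then $|S|\le152$, and
$$F=\partial^{-1}\zeta^0=\sum_{j\ge0}\kappa^{-j-1}P^j\zeta^0$$
is a computable nonzero rational vector. We prove that the following are equivalent:

- (i) $T_w\zeta\ge0$ for every $w$;
- (ii) $F\ge0$ and $f_F$ is statistically realizable;
- (iii) $[0,\zeta^0]_2\in K(S)$.

**(i) implies (ii).** Each $P^j\zeta^0$ is a sum of vectors $(T_w\zeta)^b$, so $F\ge0$.

Let $y=\kappa^{-j}(T_w\zeta)^b$. Lemma 7, with $\varphi=y/\kappa$, splits $[0,4y]_2$ into $\mu(y/\kappa)$ and $[0,4Py/\kappa]_2$. Split the latter packet into its $E_0$ and $E_1$ parts. Both again have the form just considered.

Start from $[0,4\zeta^0]_2$ and perform $j$ rounds of this operation. The leaves consist of the measure
$$\mu\Bigl(\sum_{i<j}\kappa^{-i-1}P^i\zeta^0\Bigr)\le\mu(F)$$
and residual packets of total mass $8\kappa^{-j}\langle P^j\zeta^0\rangle$, which tends to 0.

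Each residual packet $[0,4y]_2$ sits at the barycentre of $\mu(\partial^{-1}y)$, and $0\le\partial^{-1}y\le F$. It therefore lies in the convex hull of the support of $\mu(F)$. After normalizing masses, Lemma 6(b) gives (ii).

**(ii) implies (iii).** This is Lemma 6(a).

**(iii) implies (i).** Take $Y$ from Lemma 8(b). Then $\zeta^0\in Y$. If $y^b\in Y$, then $Py^b\in Y$, because $Q=\kappa I$. Since $Y$ is split, it contains $(T_0y)^0$ and $(T_1y)^1$. By induction, $Y$ contains a copy of every $T_w\zeta$. All vectors in $Y$ are nonnegative, which proves (i).

The condition $F\ge0$ can be checked directly. So an algorithm for statistical realizability, or for (iii), would contradict Rote's theorem. Here Alice has $2n=76$ inputs and $\dim W=75$. This completes the proof of Theorem 3. ∎
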